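# Complete metric spaces with ind = 0 and arbitrary covering dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that for every $n$ there is a complete metric space that has a base of clopen sets and covering dimension $n$. Thus the gap between $\operatorname{ind}$ and $\dim$ in metric spaces can be arbitrarily large. The largest gap previously known in ZFC was $1$, obtained by Roy in 1962. The proof extends the iterated cobweb construction of Banakh, Vovk and Wójcik from connectedness to cohomology in all degrees.

## 1. Introduction

Banakh, Vovk and Wójcik [2] constructed connected complete metric spaces all of whose separable subspaces are zero-dimensional. The underlying question is how far a metric space can be from zero-dimensional when its small parts look zero-dimensional. Its classical form is the *gap problem*. For separable metrizable spaces, $\operatorname{ind}=\operatorname{Ind}=\dim$. For arbitrary metrizable spaces, the Katětov–Morita theorem gives
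$$\operatorname{ind}X\le \operatorname{Ind}X=\dim X .$$
How large can $\dim X-\operatorname{ind}X$ be?

### Previous results

- Roy [16] constructed a complete metric space with $\operatorname{ind}=0$ and $\dim=1$. Later ZFC examples, such as Kulesza's [10], also have gap one.
- Mrówka [14] obtained gap two, and Kulesza [11] obtained every finite gap, under an additional axiom $S(\aleph_0)$. This axiom contradicts the continuum hypothesis, and Dougherty [4] proved its consistency from a large cardinal. These examples are not complete.
- The ZFC problem has remained open. In August 2026, Leibo [12, Question 4] asked whether ZFC gives even a *stratifiable* space with $\operatorname{ind}=0$ and $\operatorname{Ind}\ge2$.

### New results

All results below are proved in ZFC.

**Theorem A.** *Whenever $0\le k\le n\le\infty$, there is a completely metrizable space $X$ of weight at most $\beth_\omega$ with*
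$$\operatorname{ind}X=k,\qquad \operatorname{Ind}X=\dim X=n .$$

So the Katětov–Morita relation is the only relation among the three dimensions of a complete metric space. This solves the gap problem and answers Leibo's question. To my knowledge, no complete example with gap at least two was known under any hypothesis.

Theorem A follows from a resolution theorem. Call a cardinal *nonmeasurable* if every countably complete ultrafilter on it is principal. By Ulam's theorem, the nonmeasurable cardinals form an initial segment that contains $\aleph_0$ and is closed under $\theta\mapsto2^\theta$.

**Theorem B.** *Let $Z$ be a nonempty completely metrizable space of nonmeasurable cardinality, and let $0\le n<\infty$. There are a completely metrizable space $X$ with $\operatorname{ind}X=0$ and $\dim X\le n$, and a continuous surjection $\pi:X\to Z$, such that*
$$\pi^*:\check H^i(B;\mathbb Z)\to \check H^i(\pi^{-1}B;\mathbb Z)$$
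*is injective for every locally closed $B\subset Z$ and every $i\le n$. If $|Z|<\beth_\omega$, then $X$ has weight at most $\beth_\omega$.*

Large weight cannot be avoided.

**Theorem C.** *Let $X$ be metrizable, with $\operatorname{ind}X=0$ and weight at most $\aleph_k$, where $k<\omega$. If $\dim X<\infty$ or $k=1$, then $\dim X\le k$.*

In particular, under CH no metric space of weight at most $\mathfrak c$ has $\operatorname{ind}=0$ and $\dim\ge2$. Under GCH, no smaller cardinal can replace $\beth_\omega$ in Theorem A.

### Method

The space $X$ is the limit of a tower $Z=Z_0\leftarrow Z_1\leftarrow\cdots$ of complete metric spaces. The main step turns a given open set $V\subset Z_k$ into a union of clopen sets. We take a compact zero-dimensional space $P$ with a point $o$ and form
$$\bigl(V\times(P\setminus\{o\})\bigr)\ \cup\ \bigl((Z_k\setminus V)\times\{o\}\bigr).$$
This space is not metrizable. In §3 we build a higher-dimensional cobweb, which replaces it by a complete metric space without changing cohomology in low degrees. In §4 we choose $P$ so that deleting $o$ does not affect low-degree cohomology along a suitable filter. In §6 we show that cohomology classes survive in the inverse limit.

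The scheme of cobwebs followed by an inverse limit comes from [2], where Puzio's theorem [15] preserves connectedness. Section 3 also builds on Michael's theorem that bisequential spaces are biquotient images of metric spaces [13]. Punctured products like those of §4 were studied by Wiegand [17] and Aoki [1] as zero-dimensional spaces with higher sheaf cohomology. The proof of Theorem C adapts the induction in Goblot's vanishing theorem [8].

## 2. Cohomological preliminaries

All spaces are Hausdorff and all maps are continuous. We write $w(Y)$ for the larger of $\aleph_0$ and the weight of $Y$. A family of sets *converges* to a point if every neighborhood of the point contains a member of the family.

We write $H^i(Y)$ for sheaf cohomology with constant coefficients $\mathbb Z$, and $\tilde H^i(Y)$ for reduced cohomology. For closed $S\subset Y$, put $H^i_S(Y)=H^i(Y,Y\setminus S)$. We use the following standard facts [3, 9]. The first three do not require paracompactness.

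**(F1)** $H^*(Y)$ is computed by the complex $C^\bullet(Y)$ of sections of the canonical flabby resolution. This complex is a contravariant functor of $Y$, and $U\mapsto C^\bullet(U)$ is a complex of flabby sheaves on $Y$. Every reduced class vanishes on some neighborhood of any given point.

**(F2)** Cohomology is homotopy invariant and has a Mayer–Vietoris sequence for a union of two closed sets. The groups $H^i_S$ satisfy excision, have the exact sequences of pairs and triples, and turn topological sums into products.

**(F3)** If $\rho:E\to Y$ is perfect, that is, closed with compact fibers, then
$$(R^i\rho_*\mathbb Z)_y=\varinjlim_{N\ni y}H^i(\rho^{-1}N)=H^i(\rho^{-1}y).$$

**(F4)** On a paracompact space, sheaf cohomology equals Čech cohomology and vanishes above the covering dimension.

**Lemma 2.1.** *Let $\mathcal Y$ be a downward directed family of subsets of a space. Suppose that all its members contain a point $d$ and that $\mathcal Y$ converges to $d$. Then $\varinjlim_{Y\in\mathcal Y}\tilde H^i(Y)=0$ for all $i$.*

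*Proof.* A reduced class on $Y$ vanishes on $Y\cap N$ for some neighborhood $N$ of $d$, and $Y\cap N$ contains a member of $\mathcal Y$. ∎

**Lemma 2.2.** *Let $(\mathcal A_\lambda)$ be a direct system of sheaves on $B$ in which any set of at most $w(B)$ indices has an upper bound. Then $U\mapsto\varinjlim\mathcal A_\lambda(U)$ is a sheaf. It is flabby if all the $\mathcal A_\lambda$ are flabby. For closed $S\subset B$,*
$$H^i_S(B;\varinjlim\mathcal A_\lambda)=\varinjlim H^i_S(B;\mathcal A_\lambda).$$

*Proof.* Every open cover of an open subset of $B$ has a subcover of size at most $w(B)$, and it suffices to check the sheaf axioms for such covers. Each instance involves at most $w(B)$ sections and equalities, which can all be realized at one index. Flabbiness is clear. For the last assertion, take the direct limit of the canonical flabby resolutions of the $\mathcal A_\lambda$. ∎

For a map $g:E\to B$, let $H^i(E\to B)$ be the cohomology of the mapping cone $C^\bullet(B)\oplus C^{\bullet-1}(E)$. It is contravariant for commutative squares, and there is a natural exact sequence
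$$\cdots\to H^{i-1}(E)\to H^i(E\to B)\to H^i(B)\to H^i(E)\to\cdots. \tag{1}$$
For maps $E'\to E\to B$ there is a natural exact sequence
$$H^i(E\to B)\to H^i(E'\to B)\to H^i(E'\to E). \tag{2}$$

For an infinite cardinal $\theta$, a *$\theta$-family* on $E$ is a nonempty family $\mathfrak F$ of closed subsets of $E$ that is closed under intersections of at most $\theta$ members. We direct it by reverse inclusion. For $A\subset B$, put
$$H^i(A;g,\mathfrak F)=\varinjlim_{F\in\mathfrak F}H^i(F\cap g^{-1}A\to A).$$

**Definition.** The pair $(g,\mathfrak F)$ is *$n$-Vietoris* if the following holds for every $b\in B$. As $N$ ranges over the open neighborhoods of $b$ and $F$ ranges over $\mathfrak F$, all the sets $F\cap g^{-1}N$ are nonempty, and
$$\varinjlim_{N,F}\tilde H^i(F\cap g^{-1}N)=0\qquad(0\le i<n).$$
The map $g$ is *$n$-Vietoris* if $(g,\{E\})$ is. Such a map has dense image, but need not be onto.

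**Lemma 2.3.** *Let $g:E\to B$ be a map and let $\mathfrak F$ be a $w(B)$-family on $E$.*

(a) *Suppose that $H^j(U;g,\mathfrak F)=0$ for all $j<i$ and all open $U\subset B$. Then a class in $H^i(B;g,\mathfrak F)$ that vanishes near every point of $B$ is zero.*

(b) *If $(g,\mathfrak F)$ is $n$-Vietoris, then $H^i(B;g,\mathfrak F)=0$ for $i\le n$. In particular, if $g$ is $n$-Vietoris, then $H^i(B)\to H^i(E)$ is bijective for $i<n$ and injective for $i=n$. The same holds in reduced cohomology.*

*Proof.* By Lemma 2.2,
$$U\mapsto\varinjlim_F\bigl(C^\bullet(U)\oplus C^{\bullet-1}(F\cap g^{-1}U)\bigr)$$
is a complex of flabby sheaves on $B$, in nonnegative degrees. Let $\mathcal H^s$ be its cohomology sheaves. The hypercohomology spectral sequence reads
$$H^r(B;\mathcal H^s)\Rightarrow H^{r+s}(B;g,\mathfrak F).$$

In (a), $\mathcal H^s=0$ for $s<i$. Hence $H^i(B;g,\mathfrak F)=\Gamma(B,\mathcal H^i)$, which gives the assertion.

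For (b), use (1). The stalk $\mathcal H^0_b$ is the kernel of $\mathbb Z\to\varinjlim H^0(F\cap g^{-1}N)$. For $s\ge1$, the stalk $\mathcal H^s_b$ is $\varinjlim\tilde H^{s-1}(F\cap g^{-1}N)$. So $\mathcal H^s=0$ for $s\le n$, which gives the vanishing. The remaining assertions follow from (1). ∎

We will also apply this lemma over subspaces $A\subset B$, using the traces of the members of $\mathfrak F$ on $g^{-1}A$.

## 3. Higher cobwebs

A map $\ell:M\to P$ is *universally $n$-Vietoris* if, for every map $f:D\to P$, the projection
$$D\times_PM=\{(d,m):f(d)=\ell(m)\}\longrightarrow D$$
is $n$-Vietoris. Taking $D$ to be a point shows that such an $\ell$ is onto.

A space $P$ is *bisequential* if every ultrafilter converging to a point $u$ contains a decreasing sequence of sets converging to $u$.

**Theorem 3.1.** *Let $P$ be an infinite regular bisequential space and let $n\ge0$. There are a completely metrizable space $M$ with $|M|\le2^{|P|}$ and a universally $n$-Vietoris map $\ell:M\to P$.*

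*Proof.* For $n=0$, let $M$ be $P$ with the discrete topology. Now suppose that $\ell:M\to P$ works for $n$. We construct $\ell':M'\to P$ that works for $n+1$.

**Construction.** A *test at $u\in P$* is a sequence $\sigma=(K_0\supset K_1\supset\cdots)$ of closed sets that contain $u$ and converge to $u$. Let $T$ be the set of all tests at all points.

Embed $M$ as a closed bounded subset of a Banach space $\mathbb E$. Work in $\mathbb E\oplus\ell_1(T)$, and let $e_\sigma$ be the unit vectors of $\ell_1(T)$. Put
$$s_j=1-2^{-j},\qquad [m,s]_\sigma=((1-s)m,\ se_\sigma),\qquad a_\sigma=(0,e_\sigma).$$
Let $M'$ consist of the following points:

- the points of $M=M\times\{0\}$;
- the *apexes* $a_\sigma$, for $\sigma\in T$;
- the points $[m,s]_\sigma$, where $\sigma=(K_j)\in T$ and, for some $j$, we have $s_j<s\le s_{j+1}$ and $\ell(m)\in K_j$.

Clearly $|M'|\le2^{|P|}$.

The set $M'$ is closed, and hence complete. To see this, take a convergent sequence in $M'$. If its second coordinates tend to $0$, its limit lies in $M$. Otherwise $\sigma$ is eventually constant, and the parameters tend to some $s>0$. If $s=1$, the limit is $a_\sigma$. If $s_j<s\le s_{j+1}$, the corresponding points of $M$ converge and eventually lie in the closed set $\ell^{-1}K_j$. In each case the limit lies in $M'$.

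Extend $\ell$ to $\ell':M'\to P$ by setting $\ell'([m,s]_\sigma)=\ell(m)$, and $\ell'(a_\sigma)=u$ when $\sigma$ is a test at $u$. Away from the apexes, $m=x/(1-\|y\|)$ is a continuous function of $(x,y)\in M'$, so $\ell'$ is continuous there. Let $C_{\sigma,j}$ be the set of points of $M'$ whose $e_\sigma$-coordinate exceeds $s_j$. These sets form an open neighborhood base at $a_\sigma$, and $\ell'(C_{\sigma,j})\subset K_j$. So $\ell'$ is continuous everywhere.

Fix a map $f:D\to P$. For $Y\subset D$, write
$$E_Y=Y\times_PM\ \subset\ E'_Y=Y\times_PM',$$
and put $E=E_D$, $E'=E'_D$. By the inductive hypothesis and Lemma 2.3, there are natural isomorphisms
$$\tilde H^i(Y)\cong\tilde H^i(E_Y)\qquad(i<n,\ Y\subset D). \tag{3}$$

**Step 1.** *For every $Y\subset D$, the restriction $\tilde H^i(E'_Y)\to\tilde H^i(E_Y)$ is bijective for $i<n$ and injective for $i=n$.*

Since $D$ is arbitrary, we may take $Y=D$. Let $E^\circ\subset E'$ be the open set of points whose second coordinate is not an apex. Decreasing $s$ to $0$ gives a deformation retraction
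$$r:E^\circ\to E,\qquad r(x,[m,s]_\sigma)=(x,m).$$
The deformation stays in $E^\circ$ because the sets $K_j$ decrease. By Lemma 2.3, it suffices to show that the inclusion $E^\circ\to E'$ is $n$-Vietoris. The condition is clear at points of $E^\circ$.

Consider a point $(d,a_\sigma)\in E'$. Then $\sigma=(K_j)$ is a test at $f(d)$. For open $N\ni d$, put
$$W(N,j)=E'\cap(N\times C_{\sigma,j}),\qquad Y(N,j)=N\cap f^{-1}K_j .$$
The sets $W(N,j)$ form a neighborhood base at $(d,a_\sigma)$. The map
$$r:W(N,j)\cap E^\circ\longrightarrow E_{Y(N,j)} \tag{4}$$
is a homotopy equivalence. A homotopy inverse is $(x,m)\mapsto(x,[m,s_{j+1}]_\sigma)$, and the homotopy moves $s$ linearly to $s_{j+1}$.

The maps (4) commute with the inclusions obtained by shrinking $N$ and increasing $j$. The sets $Y(N,j)$ contain $d$ and converge to $d$. Hence the sets $W(N,j)\cap E^\circ$ are nonempty, and (3) and Lemma 2.1 give
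$$\varinjlim_{N,j}\tilde H^i(W(N,j)\cap E^\circ)=0\qquad(i<n).$$
This proves Step 1.

**Step 2.** *The projection $E'\to D$ is $(n+1)$-Vietoris.*

The projection is onto, and Step 1 gives the required vanishing in degrees $i<n$. Fix $d\in D$ and a reduced class $c'$ of degree $n$, defined over a neighborhood of $d$. Replacing $D$ by that neighborhood, assume $c'\in\tilde H^n(E')$. Put $c=c'|_E$ and $u=f(d)$. By Step 1, it suffices to show that $c$ vanishes over a neighborhood of $d$.

Let $\mathcal J$ be the family of closed sets $K\subset P$ containing $u$ such that $c$ vanishes on $E_{N\cap f^{-1}K}$ for some open $N\ni d$.

*(i) Every test at $u$ has a term in $\mathcal J$.* For such a test $\sigma$, the class $c'$ vanishes on some neighborhood $W(N,j)$ of $(d,a_\sigma)$. On $E^\circ$ we have $c'=r^*c$. Since (4) is a homotopy equivalence, $c$ vanishes on $E_{Y(N,j)}$. Applying this to the constant test $\{u\}$ shows that $\mathcal J\neq\emptyset$.

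*(ii) If $K,K'\in\mathcal J$, then $K\cup K'\in\mathcal J$.* Choose $N$ that works for both sets, and put $Y=N\cap f^{-1}K$ and $Y'=N\cap f^{-1}K'$. The sets $E_Y$ and $E_{Y'}$ are closed in their union and have nonempty intersection. So the sequence
$$\tilde H^{n-1}(E_{Y\cap Y'})\to\tilde H^n(E_{Y\cup Y'})\to\tilde H^n(E_Y)\oplus\tilde H^n(E_{Y'})$$
is exact, where the first group is zero if $n=0$. The restriction of $c$ therefore comes from a class in the first group. By (3) and Lemma 2.1, that class vanishes after shrinking $N$.

*(iii) Some member of $\mathcal J$ is a neighborhood of $u$.* Suppose not. By (ii), the sets $Q\setminus K$, with $Q$ a neighborhood of $u$ and $K\in\mathcal J$, form a filter base. Extend it to an ultrafilter. This ultrafilter converges to $u$ and contains no member of $\mathcal J$. Since $P$ is bisequential, the ultrafilter contains a decreasing sequence of sets converging to $u$. By regularity, their closures form a test at $u$. All terms of this test lie in the ultrafilter, contradicting (i).

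If $K$ is as in (iii), then $N\cap f^{-1}K$ is a neighborhood of $d$. This completes Step 2 and the proof. ∎

For $n=1$, the space $M$ is a graph with truncated edges, a variant of the cobweb of [2].

## 4. Deleting a corner

Let $A(\mu)=\mu\cup\{\infty\}$ be the one-point compactification of an infinite cardinal $\mu$ with the discrete topology. Fix an infinite cardinal $\theta$, and let $\theta^{+j}$ be its $j$-th successor. Put
$$P_r=A(\theta^{+1})\times\cdots\times A(\theta^{+r}),\qquad o=(\infty,\dots,\infty),$$
with $P_0=\{o\}$. These spaces are compact and zero-dimensional.

**Lemma 4.1.** *If $\theta$ is nonmeasurable, then $P_r$ is bisequential.*

*Proof.* Each $\mu=\theta^{+j}$ is nonmeasurable. So a nonprincipal ultrafilter on $A(\mu)$ contains a decreasing sequence of subsets of $\mu$ with empty intersection. Both the ultrafilter and the sequence converge to $\infty$. Principal ultrafilters are trivial to handle, so $A(\mu)$ is bisequential (compare [13]).

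For a finite product, project the ultrafilter to each factor and take the products of the resulting sets. ∎

**Proposition 4.2.** *There is a $\theta$-family $\mathfrak P_r$ on $P_r$ with the following properties.*

1. *Its members contain $o$, and it converges to $o$.*
2. *If $r\ge1$, no member equals $\{o\}$.*
3. *For every space $B$ with $w(B)\le\theta$,*
$$G^i_r:=\varinjlim_{F\in\mathfrak P_r}H^i_{B\times\{o\}}(B\times F)=0\qquad(i<r).$$

*Proof.* Put $\mathfrak P_0=\{P_0\}$. Given $\mathfrak P_r$, let $\mu=\theta^{+(r+1)}$, so that $P_{r+1}=P_r\times A(\mu)$. Let $\mathfrak P_{r+1}$ consist of all sets
$$F^+=(F\times\{\infty\})\ \cup\bigcup_{\gamma\le\alpha<\mu}(F_\alpha\times\{\alpha\}),$$
where $\gamma<\mu$, the sets $F$ and $F_\alpha$ belong to $\mathfrak P_r$, and $F_\alpha\subset F$.

These sets are closed. They form a $\theta$-family because $\mu$ is regular and larger than $\theta$. Properties 1 and 2 are immediate.

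To prove property 3, write
$$Y=B\times F,\qquad Y_\alpha=B\times F_\alpha,\qquad Y^+=B\times F^+,\qquad S=B\times\{o\}\subset Y.$$
Let $\rho:Y^+\to Y$ be the projection. Apply the exact sequence of a triple to the closed sets $S\times\{\infty\}\subset\rho^{-1}S$ of $Y^+$. After excision it becomes
$$\cdots\to H^i_{S\times\{\infty\}}(Y^+)\to H^i_{\rho^{-1}S}(Y^+)\to\prod_{\gamma\le\alpha<\mu}H^i_S(Y_\alpha)\to\cdots. \tag{5}$$
We take the direct limit over $F^+\in\mathfrak P_{r+1}$.

The first term becomes $G^i_{r+1}$.

The sets $F_\alpha$ can be shrunk independently, and $\gamma$ can be increased. So the third term becomes
$$\Pi^i=(G^i_r)^\mu\big/\{\text{sequences with bounded support}\}.$$

We claim that restriction to $Y\times\{\infty\}$ identifies the limit of the middle term with $G^i_r$. The map $\rho$ is perfect, and its fibers are closed subsets of $A(\mu)$ containing $\infty$. By (F3), $R^j\rho_*\mathbb Z=0$ for $j>0$, and
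$$\rho_*\mathbb Z=\mathbb Z_Y\oplus\bigoplus_{\gamma\le\alpha<\mu}\mathbb Z_{Y_\alpha}.$$
Here $\mathbb Z_{Y_\alpha}$ is the direct image of the constant sheaf on the closed set $Y_\alpha$. The first summand maps into $\rho_*\mathbb Z$ by pullback. The others map in by extension by zero from the clopen sets $Y_\alpha\times\{\alpha\}$. The resulting map is an isomorphism on stalks.

The Leray spectral sequence now gives
$$H^i_{\rho^{-1}S}(Y^+)=\rho^*H^i_S(Y)\ \oplus\ H^i_S\Bigl(Y;\bigoplus_{\gamma\le\alpha<\mu}\mathbb Z_{Y_\alpha}\Bigr).$$
The cardinal $\mu$ is regular and $w(Y)<\mu$. By Lemma 2.2, each class in the second summand comes from $\bigoplus_{\gamma\le\alpha<\gamma'}\mathbb Z_{Y_\alpha}$ for some $\gamma'<\mu$. It therefore vanishes when $\gamma$ is replaced by $\gamma'$. This proves the claim.

Thus (5) yields an exact sequence
$$\Pi^{i-1}\to G^i_{r+1}\to G^i_r\to\Pi^i .$$
The last map sends a class to the corresponding constant sequence, because $\rho^*c$ restricts to $c|_{Y_\alpha}$ on $Y_\alpha\times\{\alpha\}$. So the last map is injective. For $i\le r$, we have $\Pi^{i-1}=0$ by induction. Hence $G^i_{r+1}=0$ for $i\le r$. ∎

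## 5. Two operations on complete metric spaces

Fix $n\ge0$. A *$\theta$-step over $Z$* consists of a completely metrizable space $Z'$, a map $p:Z'\to Z$, and a $\theta$-family $\mathfrak F$ on $Z'$ such that
$$H^i(A;p,\mathfrak F)=0\qquad\text{for all }A\subset Z\text{ and }i\le n. \tag{6}$$

In this section, $Z$ is completely metrizable and $\theta\ge|Z|$ is an infinite nonmeasurable cardinal. Note that $w(Z)\le\theta$.

**Proposition 5.1.** *For every open $V\subset Z$ there is a $\theta$-step $(Z',p,\mathfrak F)$ such that $p^{-1}V$ is a union of clopen subsets of $Z'$, and $|Z'|\le2^{\theta^{+(n+1)}}$.*

*Proof.* Let $P=P_{n+1}$ and $\mathfrak P=\mathfrak P_{n+1}$. By Lemma 4.1 and Theorem 3.1, there is a universally $n$-Vietoris map $\ell:M\to P$, with $M$ completely metrizable and $|M|\le 2^{|P|}$. Put
$$Z'=\{(z,m)\in Z\times M:\ z\in V\iff\ell(m)\ne o\},\qquad p(z,m)=z.$$
This set is the union of an open set and a closed set in $Z\times M$. It is therefore a $G_\delta$ set, and so is completely metrizable.

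For $Q\subset P$, write $\hat Q=\{(z,m)\in Z':\ell(m)\in Q\}$. Then $p^{-1}V$ is the union of the clopen sets $\hat Q$, where $Q$ ranges over the clopen subsets of $P$ that miss $o$.

Let $\mathfrak F=\{\hat F:F\in\mathfrak P\}$, which is a $\theta$-family. By Lemma 2.3(b), it suffices to check the $n$-Vietoris condition over every subspace $A\subset Z$. Fix $z\in A$. For a relatively open neighborhood $N$ of $z$ in $A$ and for $F\in\mathfrak P$, put
$$D(N,F)=\{(y,u)\in N\times F:\ y\in V\iff u\ne o\}.$$
Then $\hat F\cap p^{-1}N$ is naturally homeomorphic to $D(N,F)\times_PM$. Since $\ell$ is universally $n$-Vietoris, it remains to show that the sets $D(N,F)$ are nonempty and that
$$\varinjlim_{N,F}\tilde H^i(D(N,F))=0\qquad(i<n).$$

If $z\notin V$, the sets $D(N,F)$ contain $(z,o)$ and converge to it. So Lemma 2.1 applies.

If $z\in V$, we may assume $N\subset V$. Then $D(N,F)=N\times(F\setminus\{o\})$, which is nonempty. Consider the exact sequence
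$$\tilde H^i(N\times F)\to\tilde H^i(D(N,F))\to H^{i+1}_{N\times\{o\}}(N\times F).$$
In the direct limit, the first term vanishes by Lemma 2.1. The last term vanishes for $i<n$ by Proposition 4.2. So the middle term vanishes too. ∎

The second operation is used only to bound the dimension from above. A cover has *multiplicity at most $n+1$* if no point lies in more than $n+1$ of its members.

**Proposition 5.2.** *For every open cover $\mathcal V$ of $Z$ there is a $\theta$-step $(Z',p,\{Z'\})$ such that $p^{-1}\mathcal V$ has an open refinement of multiplicity at most $n+1$, and $|Z'|\le2^\theta$.*

*Proof.* Choose a locally finite closed cover $(C_t)_{t\in T}$ refining $\mathcal V$. Let $\Delta\subset\ell_1(T)$ be the closed set of probability vectors with at most $n+1$ nonzero coordinates. Put
$$Z'=\{(z,y)\in Z\times\Delta:\ z\in C_t\text{ whenever }y_t>0\},\qquad p(z,y)=z.$$
This set is closed in $Z\times\Delta$. The open sets $\{y_t>0\}$ form the required refinement.

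Over a small neighborhood $N$ of any point of $Z$, the space $Z'$ is a closed subset of the product of $N$ with a compact polyhedron. Hence $p$ is perfect, and so is its restriction over any $A\subset Z$.

Each fiber is the $n$-skeleton of a nonempty finite simplex. This gives the cardinality bound, and it shows that the fibers have zero reduced cohomology in degrees below $n$. Now (F3) and Lemma 2.3(b) give (6). ∎

## 6. Passing to the inverse limit

**Proposition 6.1.** *Let $Z_0$ be completely metrizable. For each $k\ge0$, let $(Z_{k+1},p_k,\mathfrak F_{k+1})$ be a $\theta_k$-step over $Z_k$, where $\theta_k\ge w(Z_j)$ for all $j\le k$. Let $X=\varprojlim Z_k$, with projections $\pi_k:X\to Z_k$. Then*
$$H^i(B)\to H^i(\pi_0^{-1}B)$$
*is injective for every locally closed $B\subset Z_0$ and every $i\le n$.*

*Proof.* Fix a complete metric on each $Z_k$. Let $\mathfrak G_k$ consist of all sets
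$$\bigcap_{j>k}\pi_j^{-1}F_j,\qquad F_j\in\mathfrak F_j.$$
This is a $w(Z_k)$-family on $X$. For $A\subset Z_k$, put
$$R^i_k(A)=H^i(A;\pi_k,\mathfrak G_k).$$

We show that $R^i_k(B)=0$ for all $k$, all locally closed $B\subset Z_k$, and all $i\le n$. This suffices. Indeed, for $k=0$ it follows from (1) that the map
$$H^i(B)\to\varinjlim_{G\in\mathfrak G_0}H^i(G\cap\pi_0^{-1}B)$$
is then injective, and this map factors through $H^i(\pi_0^{-1}B)$.

Suppose the assertion fails. Let $i\le n$ be the least degree in which it fails for any $k$ and any locally closed set. Choose $k$, a locally closed $B\subset Z_k$, and a nonzero element of $R^i_k(B)$. Represent this element by
$$c\in H^i(G_k\cap\pi_k^{-1}B\to B),\qquad G_k=\bigcap_{j>k}\pi_j^{-1}F_j .$$
Keep these sets $F_j$ fixed. For $j\ge k$, define
$$G_j=\bigcap_{r>j}\pi_r^{-1}F_r,\qquad B_k=B,\qquad B_{j+1}=F_{j+1}\cap p_j^{-1}B_j .$$
The set $X_B=G_j\cap\pi_j^{-1}B_j$ does not depend on $j$.

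For locally closed $A\subset B_j$, the class $c$ pulls back to a class
$$c_A\in H^i(G_j\cap\pi_j^{-1}A\to A).$$
Call $A$ *essential* if $c_A$ has nonzero image in $R^i_j(A)$. The set $B$ is essential, and every essential set is nonempty.

**Claim 1.** *Every essential $A\subset B_j$ contains an essential set that is closed in $Z_j$ and whose image in each $Z_r$, $r\le j$, has diameter at most $2^{-j}$.*

By the minimality of $i$, Lemma 2.3(a) applies over $A$. So there is a point $a\in A$ such that the class does not vanish on any neighborhood of $a$ in $A$. Intersect $A$ with a sufficiently small closed ball about $a$. The intersection is closed in $Z_j$ because $A$ is locally closed, and it has the required properties.

**Claim 2.** *If $A\subset B_j$ is essential, then so is $A^+=F_{j+1}\cap p_j^{-1}A$.*

Suppose not. Then there is $G'\in\mathfrak G_{j+1}$ with $G'\subset G_{j+1}$ such that $c$ pulls back to zero in $H^i(X'\to A^+)$, where $X'=G'\cap\pi_{j+1}^{-1}A^+$.

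Apply (2) to $X'\to A^+\to A$. It shows that the pullback of $c$ to $H^i(X'\to A)$ comes from a class $e\in H^i(A^+\to A)$. By (6), there is $F\in\mathfrak F_{j+1}$ with $F\subset F_{j+1}$ such that $e$ vanishes in $H^i(F\cap p_j^{-1}A\to A)$.

Put $G''=G'\cap\pi_{j+1}^{-1}F$, which belongs to $\mathfrak G_j$. By naturality, $c_A$ vanishes in $H^i(G''\cap\pi_j^{-1}A\to A)$. So $A$ is not essential, a contradiction. This proves Claim 2.

Applying the two claims alternately, we obtain essential sets $A_j\subset B_j$ for $j\ge k$ such that:

- $A_j$ is closed in $Z_j$;
- $p_j(A_{j+1})\subset A_j$;
- the image of $A_j$ in $Z_r$ has diameter at most $2^{-j}$ for every $r\le j$.

Choose $a_j\in A_j$. For each $r$, the images of the points $a_j$ in $Z_r$ form a Cauchy sequence. Let $x_r$ be its limit. Then $x=(x_r)$ is a point of $X$, and $x_j\in A_j$ for all $j\ge k$. Hence $x\in X_B$. Moreover, the sets $\pi_j^{-1}A_j$ converge to $x$, and the images of the sets $A_j$ in $Z_k$ converge to $x_k$.

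Consider pairs $(W,U)$, where $U$ is an open neighborhood of $x_k$ in $B$ and $W$ is an open neighborhood of $x$ in $X_B\cap\pi_k^{-1}U$. In the direct limit over these pairs, $H^*(U)\to H^*(W)$ becomes the identity map of the cohomology of a point. So (1) gives $\varinjlim H^i(W\to U)=0$.

Thus $c$ vanishes in $H^i(W\to U)$ for some such pair. For large $j$, the set $A_j$ maps into $U$, and $G_j\cap\pi_j^{-1}A_j\subset W$. Then $c_{A_j}=0$, although $A_j$ is essential. This contradiction proves the proposition. ∎

## 7. Proofs of Theorems A and B

We use Vopěnka's criterion [6, Theorem 7.3.1]. It states that a metric space has $\dim\le n$ if it has a sequence of open covers of multiplicity at most $n+1$, each refining the preceding one, whose meshes tend to zero.

**Proof of Theorem B.** We construct a tower as in Proposition 6.1, with $Z_0=Z$ and
$$\theta_k=\max(\aleph_0,|Z_0|,\dots,|Z_k|).$$
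By the cardinality bounds in §5, every $\theta_k$ is nonmeasurable. If $|Z|<\beth_\omega$, then every $\theta_k$ is less than $\beth_\omega$.

Fix in advance distinct odd integers $r(k,j)\ge k$, for $k,j\in\omega$. When $Z_k$ has been constructed, choose a complete metric $d_k\le1$ on it. Also choose a base $\bigcup_j\mathcal B_{k,j}$ in which each family $\mathcal B_{k,j}$ is discrete, and put $V_{k,j}=\bigcup\mathcal B_{k,j}$.

Define the step over $Z_r$ as follows.

- *If $r=r(k,j)$,* apply Proposition 5.1 to the preimage of $V_{k,j}$ in $Z_r$. At any other odd $r$, apply it to the empty set.
- *If $r$ is even,* choose an open cover $\mathcal V_r$ of $Z_r$ whose members have images of diameter at most $2^{-r}$ in each of $Z_0,\dots,Z_r$. If $r\ge2$, also require $\mathcal V_r$ to refine the preimage of the previously defined cover $\mathcal U_{r-2}$. Apply Proposition 5.2, and let $\mathcal U_r$ be the resulting cover of $Z_{r+1}$.

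Let $X=\varprojlim Z_k$ and $\pi=\pi_0$. The metric
$$d(x,y)=\sup_k2^{-k}d_k(x_k,y_k)$$
on $X$ is complete, and $w(X)\le\sup_k\theta_k$.

Proposition 6.1 and (F4) give the injectivity in Čech cohomology. Taking $B$ to be a point and $i=0$ shows that $\pi$ is onto.

For even $r$, the open cover $\pi_{r+1}^{-1}\mathcal U_r$ of $X$ has multiplicity at most $n+1$ and mesh at most $2^{-r}$. Each of these covers refines the preceding one. So $\dim X\le n$.

It remains to show that $\operatorname{ind}X=0$. The sets $\pi_k^{-1}U$ with $U\in\mathcal B_{k,j}$ form a base of $X$. Let $x\in\pi_k^{-1}U$. By step $r(k,j)$, there is a clopen set $C\subset X$ with
$$x\in C\subset\pi_k^{-1}V_{k,j}.$$
Since $\mathcal B_{k,j}$ is discrete, $U$ is relatively clopen in $V_{k,j}$. Therefore $C\cap\pi_k^{-1}U$ is clopen in $C$, and hence in $X$. It contains $x$ and lies in $\pi_k^{-1}U$. So the clopen sets form a base of $X$. ∎

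**Proof of Theorem A.** For $1\le n<\infty$, apply Theorem B to the sphere $S^n$. We obtain a completely metrizable space $X_n$ of weight at most $\beth_\omega$ with
$$\operatorname{ind}X_n=0,\qquad\dim X_n\le n,\qquad \check H^n(X_n;\mathbb Z)\ne0.$$
By (F4), $\dim X_n=n$.

Let $X_0$ be a point, and let $X_\infty$ be the topological sum of all the $X_n$. For $0\le k\le n\le\infty$, take the topological sum of $X_n$ and $[0,1]^k$, where $[0,1]^\infty$ is the Hilbert cube. This space has $\operatorname{ind}=k$ and $\dim=n$. It has $\operatorname{Ind}=n$ by the Katětov–Morita theorem. ∎

## 8. Proof of Theorem C

Let $\mathcal A$ be a sheaf of abelian groups on $X$.

**Claim.** *If $\mathcal U$ is a family of at most $\aleph_k$ clopen sets, then the alternating Čech groups $\check H^i(\mathcal U;\mathcal A)$ vanish for $i>k$.*

We use induction on $k$. For $k=0$, the sets $U_j\setminus\bigcup_{l<j}U_l$ form a clopen partition of $\bigcup\mathcal U$. Their characteristic functions form a locally constant partition of unity. This gives the usual contraction of the Čech complex in positive degrees.

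Let $k\ge1$, let $\mathcal U=(U_\beta)_{\beta<\omega_k}$, and let $c$ be a cocycle of degree $i>k$. We define a cochain $b$ with $\delta b=c$ on increasing tuples, by recursion on the last index.

Suppose that $b$ is defined, and satisfies $\delta b=c$, on tuples below $\beta$. Then
$$e=c(\,\cdot\,,\beta)-(-1)^i\,b|_{U_\beta}$$
is an $(i-1)$-cochain of the family $(U_\alpha\cap U_\beta)_{\alpha<\beta}$. It is a cocycle, because $\delta c=0$ gives $\delta(c(\,\cdot\,,\beta))=(-1)^ic|_{U_\beta}$. This family has at most $\aleph_{k-1}$ members, so by induction $e=\delta h$ for some $h$. Put $b(\,\cdot\,,\beta)=h$. Then $\delta b=c$ also holds on tuples ending in $\beta$. This proves the claim.

Every open cover of $X$ is refined by a cover consisting of at most $\aleph_k$ clopen sets. By the claim and (F4), $H^i(X;\mathcal A)=0$ for all $i>k$ and all $\mathcal A$. In particular,
$$H^i(X,A;\mathbb Z)=0\qquad(i>k,\ A\subset X\text{ closed}).$$
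That is, the integral cohomological dimension of $X$ is at most $k$.

For finite-dimensional metrizable spaces, integral cohomological dimension equals $\dim$. This is Alexandroff's theorem, which holds in this generality by Dowker's version of the Hopf extension theorem [5]. It settles the case $\dim X<\infty$.

If $k=1$, then $H^1(X)\to H^1(A)$ is onto for every closed $A\subset X$. On metrizable spaces, $H^1$ classifies maps to $S^1$ up to homotopy. By Borsuk's homotopy extension theorem, every map $A\to S^1$ therefore extends over $X$. This is equivalent to $\dim X\le1$ [7]. ∎
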